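\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}

\title[A dimension-free volume gap]{A dimension-free volume gap for minimal submanifolds of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed minimal submanifold of a round sphere is either a great sphere or has more than $\frac{17}{16}$ times the volume of a great sphere of the same dimension. This holds in every dimension and codimension, without any assumption on topology or stability. The best constant with this property is at most $\sqrt2$. The same bound holds for the Gaussian area of every non-flat self-shrinker. As a consequence, the density thresholds in the regularity theorems of Allard and of Brakke and White can be chosen to be universal. We also get a gap for the Li--Yau conformal volume of every closed manifold that is not a boundary.
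\end{abstract}

\maketitle

\section{Introduction}

The Willmore energy of a closed immersed surface $f:\Sigma\to\R^n$ is the number
\begin{align*}
 \W(f):=\frac14\int_\Sigma |H|^2\,d\mu .
\end{align*}
Here and below, $H$ is the trace of the second fundamental form. Round spheres have energy $4\pi$. If $f$ is the stereographic image of a minimal surface in $\Sp^n$, then $\W(f)$ is the area of that surface.

The basic lower bound in high codimension is the inequality $\W(f)\geq 4\pi\theta$ of Li and Yau \cite{LiYau}, where $\theta$ is the multiplicity of any point. It is a form of the monotonicity formula. Li and Yau also found the least energy of a projective plane, which is the area $6\pi$ of the Veronese surface. Both facts enter the proof by Breuning, Hirsch and M\"ader-Baumdicker \cite{BHM} that there is an embedded minimizing Klein bottle in $\R^n$, $n\geq4$.

The monotonicity formula alone does not tell how far above the round sphere the next example has to lie. Kusner asked whether every surface other than the sphere has energy at least $6\pi$. This is known in $\R^3$ by Marques and Neves \cite{MN}, for tori by Ni and Wang \cite{NW}, and for surfaces in $\R^4$ with non-zero Euler normal number by Carlotto, Li and Wang \cite{CLW}. Bernstein and Ketover \cite{BK} showed that the least energy among non-orientable surfaces of odd genus in $\Sp^n$, $n\geq 4$, is the area of a minimal surface. This leads to the following question, which makes sense in every dimension and is the subject of this paper:
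\begin{quote}
By which factor must the volume of a closed minimal submanifold $M^m$ of $\Sp^n$ exceed $\Vol(\Sp^m)$, if $M$ is not a great sphere?
\end{quote}
The factor is the density of the cone over $M$. So the question also asks for the least density at which a minimal variety can be singular.

Allard's theorem \cite{Allard} gives a factor $1+\eps(m,n)$. Cheng, Li and Yau \cite{CLY} obtained explicit factors by a heat kernel comparison, but they tend to $1$ as $m\to\infty$; see also \cite{GeLi}. For hypersurfaces, a conjecture of Solomon and Yau \cite{Yau} says that the least factor belongs to a Clifford hypersurface. The factors of the Clifford hypersurfaces $\Sp^k\times\Sp^k$ tend to $\sqrt2$. Ilmanen and White \cite{IW} proved the bound $\sqrt2$ for topologically non-trivial area-minimizing hypercones with an isolated singularity, and Bernstein and Wang \cite{BW} removed the minimizing assumption in low dimensions. To our knowledge, no factor that stays away from $1$ as $m\to\infty$ was known for general minimal submanifolds. Our first result provides one.

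\begin{theorem}\label{thmvol}
Let $f:M\to\Sp^n$ be a minimal immersion of a closed $m$-dimensional manifold. If
\begin{align*}
 \Vol(M)\leq \tfrac{17}{16}\Vol(\Sp^m),
\end{align*}
then $f$ is an embedding onto a great sphere.
\end{theorem}

Minimal cones are special \emph{self-shrinkers}, by which we mean solutions of $H=-y^\perp$, where $y$ is the position vector. The \emph{Gaussian area} of an $m$-dimensional submanifold or varifold with area measure $\mu$ is
\begin{align*}
 \Theta:=(2\pi)^{-\frac m2}\int e^{-\frac{|y|^2}{2}}\,d\mu(y).
\end{align*}
For a cone this is the density at the vertex. Closed self-shrinking hypersurfaces have $\Theta>\sqrt2$ by the work of Colding, Ilmanen, Minicozzi and White \cite{CIMW}. We prove a bound that needs neither compactness, nor smoothness, nor codimension one.

\begin{theorem}\label{thmshr}
Let $V\neq0$ be an integral $m$-varifold in $\R^n$ with generalized mean curvature $H=-y^\perp$ and Gaussian area $\Theta\leq\frac{17}{16}$. Then $V$ is a plane through the origin with multiplicity one.
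\end{theorem}

It follows that the density thresholds in the regularity theorems of Allard \cite{Allard} and of Brakke and White \cite{Brakke,White} can be chosen independently of the dimensions.

\begin{corollary}\label{correg}\leavevmode
\begin{enumerate}
\item Let $V$ be an integral $m$-varifold in an open subset of $\R^n$ with generalized mean curvature in $L^p_{\rm loc}$, $p>m$. Near every point of its support with density at most $\frac{17}{16}$, $V$ is an embedded $C^{1,\alpha}$ submanifold of multiplicity one, for some $\alpha>0$.
\item At the first singular time of a mean curvature flow of closed submanifolds of $\R^n$, every singular point has Gaussian density greater than $\frac{17}{16}$.
\end{enumerate}
\end{corollary}

Li and Yau derived their bound for $\R P^2$ from the \emph{conformal volume} $V_c(f):=\sup_\Phi\Vol(\Phi\circ f)$, where $\Phi$ runs through the M\"obius transformations of $\Sp^n$. Together with the filling argument of Bernstein and Ketover, Corollary~\ref{correg} gives a gap for this quantity in all dimensions. It applies to every manifold of odd Euler characteristic, for example to $\R P^{2k}$.

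\begin{proposition}\label{propconf}
Let $M$ be a closed $m$-manifold that is not the boundary of a compact manifold. Then every immersion $f:M\to\Sp^n$ satisfies $V_c(f)>\frac{17}{16}\Vol(\Sp^m)$.
\end{proposition}

A part of our argument works in the whole range $\Theta<2$, which for surfaces is the range $\W<8\pi$. There it yields an eigenvalue bound in any codimension, in the spirit of the theorem of Choi and Wang \cite{ChoiWang} for embedded hypersurfaces.

\begin{proposition}\label{propeig}
Let $M$ be a closed $m$-manifold, minimally immersed in $\Sp^n$, with $\Vol(M)=\Theta\Vol(\Sp^m)$ and $\Theta<2$. Then $\lambda_1(M)\geq\frac{m-1}{12}(2-\Theta)^2$.
\end{proposition}

The paper is organized as follows. In Section~\ref{Section1} we compare the heat semigroup of a self-shrinker with the restriction of the Euclidean Mehler kernel. They differ by at most $\Theta-1$ in the operator norm. Section~\ref{Section2} is about the Gaussian average $A$ of the projections onto the tangent planes. If $\Theta\leq\frac{17}{16}$, we show that $A$ has no eigenvalue in $(0,\frac14)$, and that $\tr(A-A^2)$ is bounded by a fixed multiple of $\Theta-1$. Only a plane satisfies both conditions. The estimates are made in $L^2$ of the Gaussian measure and use no covering argument, which is why the dimension does not enter. In Section~\ref{Section3} we pass to varifolds and finish the proofs.

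\begin{remark}
The constant $\frac{17}{16}$ is not optimal, and we do not reach the conjectured sharp values. In particular, Kusner's question is not answered here. In Corollary~\ref{correg} only the threshold is universal. We make no such claim about the size of the regular neighborhood or about the estimates in it.
\end{remark}

\section{The Mehler kernel on a self-shrinker}\label{Section1}

Let $\Sigma\subset\R^n$ be an $m$-dimensional submanifold. We write $P_y$ and $P_y^\perp$ for the orthogonal projections onto its tangent and normal space at $y$. The gradient in $\R^n$ is $D$, and the gradient on $\Sigma$ is $\nabla$. We put $d\gamma:=(2\pi)^{-m/2}e^{-|y|^2/2}d\mu$, so that $\Theta=\gamma(\Sigma)$.

\begin{definition}
A \emph{regular shrinker} is a non-empty smooth embedded submanifold $\Sigma\subset\R^n$ without boundary, with $H=-y^\perp$ and $\Theta<\infty$, of one of the following two types:
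\begin{enumerate}
\item $\Sigma$ is a closed subset of $\R^n$;
\item $m\geq2$ and $\Sigma=\{rz: r>0,\ z\in M\}$ for a closed minimal submanifold $M\subset\Sp^{n-1}$.
\end{enumerate}
Its \emph{excess} is $\eps:=\Theta-1$.
\end{definition}

In this section and the next, $\Sigma$ is a regular shrinker. We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\gamma)$, and by $\langle\cdot,\cdot\rangle$ the Euclidean scalar product. Operators act on vector and matrix valued functions componentwise, and matrices carry the Hilbert--Schmidt norm.

The operator $L:=\Delta-\langle y,\nabla\,\cdot\,\rangle$ is symmetric in $L^2(\gamma)$. If $u$ is a function on $\R^n$, then the equation $H=-y^\perp$ gives
\begin{align}\label{Lamb}
 Lu=\tr(P_yD^2u)-\langle y,Du\rangle\quad\text{on }\Sigma.
\end{align}
We use the same letter for the Friedrichs extension of $L$. Let $S_t=e^{tL}$ be its semigroup and $p_t(x,y)\geq0$ the symmetric kernel of $S_t$ with respect to $\gamma$, see \cite{Grigoryan}.

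For $t>0$ we always abbreviate
\begin{align*}
 \rho:=e^{-t},\qquad \tau:=1-\rho^2 .
\end{align*}
The $m$-dimensional Mehler kernel is
\begin{align}\label{mehler}
\begin{split}
 K_t(x,y)&:=\tau^{-\frac m2}\exp\Big(\frac{|y|^2}{2}-\frac{|y-\rho x|^2}{2\tau}\Big)\\
 &\phantom{:}=\tau^{-\frac m2}\exp\Big(-\frac{\rho^2|x|^2-2\rho\langle x,y\rangle+\rho^2|y|^2}{2\tau}\Big),
\end{split}
\end{align}
where $x,y\in\R^n$. It is symmetric. Together with all its derivatives it decays faster than any power of $|y|$, locally uniformly in $(t,x)$. We define $K_t\varphi(x):=\int_\Sigma K_t(x,y)\varphi(y)\,d\gamma(y)$.

\begin{theorem}\label{thmcomp}
We have $\eps\geq 0$. For all $t>0$,
\begin{align*}
 K_t\geq p_t\ \text{ on }\Sigma\times\Sigma\qquad\text{and}\qquad \|K_t\varphi-S_t\varphi\|\leq\eps\|\varphi\|\ \text{ for }\varphi\in L^2(\gamma).
\end{align*}
\end{theorem}

\begin{remark}
The first inequality is the analogue for shrinkers of the heat kernel comparison of Cheng, Li and Yau \cite{CLY}. Evaluating such an inequality on the diagonal brings in the factor $\tau^{-m/2}$ and thus the dimension. The second inequality is free of it.
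\end{remark}

The proof needs three lemmas. The first one collects standard facts. The role of the coordinate functions as eigenfunctions of $L$ is familiar from the work of Colding and Minicozzi \cite{CM}.

\begin{lemma}\label{lemcut}
There are compactly supported Lipschitz functions $\chi_j:\Sigma\to[0,1]$ with $\chi_j\to1$ pointwise and $\|\nabla\chi_j\|\to0$. The space $C_c^\infty(\Sigma)$ is dense in $W^{1,2}(\gamma)$. Constants and linear functions $\ell(y)=\langle y,v\rangle$ belong to the domain of $L$, and $L1=0$, $L\ell=-\ell$.
\end{lemma}

\begin{proof}
If $\Sigma$ is a closed subset we take $\chi_j(y)=\chi(|y|^2/j^2)$, where $\chi$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $\Sigma$ is a cone we multiply by a logarithmic cut-off at the origin, using $m\geq2$. The density statement follows by truncating, multiplying with $\chi_j$ and mollifying. Hence the domain of $L$ consists of all $\varphi\in W^{1,2}(\gamma)$ with $L\varphi\in L^2(\gamma)$.

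By \eqref{Lamb} it remains to check that $|y|\in L^2(\gamma)$. This is clear for cones. In the other case
\begin{align*}
 \int\chi_j\,(2m-2|y|^2)\,d\gamma=\int\chi_j\,L|y|^2\,d\gamma=-\int\langle\nabla\chi_j,\nabla|y|^2\rangle\,d\gamma\geq0,
\end{align*}
so that $\int|y|^2d\gamma\leq m\Theta$.
\end{proof}

All error terms in this paper are expressed by the normal vector
\begin{align*}
 Z_t(x,y):=\frac{\rho}{\tau}\,P_y^\perp(x-\rho y),\qquad x\in\R^n,\ y\in\Sigma,
\end{align*}
and by the function
\begin{align*}
 q_t(x):=\int_\Sigma|Z_t(x,y)|^2K_t(x,y)\,d\gamma(y).
\end{align*}

\begin{lemma}\label{lemid}
Let $x\in\R^n$. Then
\begin{align}\label{super}
 (\partial_t-L_y)K_t(x,y)=|Z_t(x,y)|^2K_t(x,y).
\end{align}
If $X:\Sigma\to\R^n$ is smooth with $|X|+|\nabla X|\leq C(1+|y|)$, then
\begin{align}\label{firstvar}
 \int \dv_\Sigma X\;K_t(x,y)\,d\gamma(y)=\int\Big\langle X,\frac{y-\rho x}{\tau}+Z_t(x,y)\Big\rangle K_t(x,y)\,d\gamma(y).
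\end{align}
\end{lemma}

\begin{proof}
By symmetry, $h:=\log K_t=-\frac m2\log\tau+\frac{|x|^2}{2}-\frac{|x-\rho y|^2}{2\tau}$. Thus
\begin{align*}
 \xi:=D_yh=\frac\rho\tau(x-\rho y),\qquad D_y^2h=-\frac{\rho^2}{\tau}\operatorname{Id}.
\end{align*}
With $\rho'=-\rho$, $\tau'=2\rho^2$ and \eqref{Lamb} we get
\begin{align*}
 \frac{\partial_tK_t}{K_t}=-\frac{m\rho^2}{\tau}-\langle y,\xi\rangle+|\xi|^2,\qquad
 \frac{L_yK_t}{K_t}=-\frac{m\rho^2}{\tau}-\langle y,\xi\rangle+|P_y\xi|^2 .
\end{align*}
As $P_y^\perp\xi=Z_t(x,y)$, this is \eqref{super}.

Next, $K_t(x,y)\,d\gamma(y)=G\,d\mu(y)$ with $G:=(2\pi\tau)^{-m/2}e^{-|y-\rho x|^2/2\tau}$. For compactly supported $X$, the formula $\int\dv_\Sigma(GX)\,d\mu=-\int\langle H,GX\rangle\,d\mu$ reads
\begin{align*}
 \int G\dv_\Sigma X\,d\mu=\int G\,\Big\langle X,\frac{P_y(y-\rho x)}{\tau}+P_y^\perp y\Big\rangle d\mu .
\end{align*}
This is \eqref{firstvar}, because $P^\perp_y\big(y-\frac{y-\rho x}{\tau}\big)=Z_t(x,y)$. For general $X$ we apply it to $\chi_jX$ and use that $|X|K_t(x,\cdot)$ is bounded.
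\end{proof}

The next lemma is Huisken's monotonicity formula \cite{Huisken} in our variables. What matters for us is that the remainder has the same integral $\eps$ at every point of $\Sigma$.

\begin{lemma}\label{lemmass}
We have $K_t1\leq\Theta$ on $\R^n$. If $\varphi$ is bounded and continuous, then $K_t\varphi\to\varphi$ locally uniformly on $\Sigma$ as $t\to0$. Moreover,
\begin{align}\label{mass}
 \int_0^\infty q_t(x)\,dt=\eps\qquad\text{for all }x\in\Sigma .
\end{align}
\end{lemma}

\begin{proof}
The function $K_t(x,\cdot)$ lies in the domain of $L$, so $\int L_yK_t\,d\gamma(y)=0$. By \eqref{super} we get $\partial_tK_t1=q_t\geq0$. We have
\begin{align}\label{swap}
 K_t(x,y)=\tau^{-\frac m2}\,e^{\frac{|x|^2}{2}}\,e^{-\frac{|x-\rho y|^2}{2\tau}} .
\end{align}
Dominated convergence shows that $K_t1(x)\to\Theta$ as $t\to\infty$, hence $K_t1\leq\Theta$.

Let $x$ vary in a compact subset of $\Sigma$, let $r>0$ be small, and let $t\to0$. By \eqref{swap}, $K_t(x,y)\to0$ uniformly for $|y-x|\geq r$. On $\Sigma\cap B_r(x)$ the measure $K_t(x,y)\,d\gamma(y)$ is $G\,d\mu$. The Gaussian $G$ has width $\sqrt\tau$, and its center $\rho x$ is at distance $O(\tau)$ from $x$. After rescaling by $\sqrt\tau$, this measure converges to the standard Gaussian on $T_x\Sigma$. Thus $K_t\varphi(x)\to\varphi(x)$. The choice $\varphi=1$ gives \eqref{mass}.
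\end{proof}

\begin{remark}
The monotonicity of $K_t1$ uses only the first variation formula. So it also holds for an integral varifold with $H=-y^\perp$ and $\Theta<\infty$. In that case $K_t1(x)$ tends to the density $\theta(x)$ as $t\to0$, and we recover the well-known counterpart of the Li--Yau inequality,
\begin{align}\label{liyau}
 \theta(x)\leq\Theta\qquad\text{for all }x\in\R^n .
\end{align}
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thmcomp}]
By \eqref{mass} we have $\eps\geq0$. Let $0\leq\varphi\in C_c^\infty(\Sigma)$ and $u(t,\cdot):=K_t\varphi$. By the symmetry of $K_t$ and the last two lemmas, $u\geq0$, $(\partial_t-L)u\geq0$, and $u$ is continuous up to $t=0$ with initial value $\varphi$. On each smooth relatively compact domain containing $\spt\varphi$, the maximum principle shows that $u$ lies above the solution of the heat equation with initial value $\varphi$ and boundary value zero. Along an exhaustion these solutions increase to $S_t\varphi$, see \cite{Grigoryan}. Hence $K_t\geq p_t$.

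The kernel $R_t:=K_t-p_t$ is therefore non-negative and symmetric. As $S_t1=1$ by Lemma~\ref{lemcut}, it satisfies $\int R_t(x,y)\,d\gamma(y)\leq\eps$. It follows that
\begin{align*}
 \|R_t\varphi\|^2\leq\eps\iint R_t(x,y)\varphi(y)^2\,d\gamma(y)\,d\gamma(x)\leq\eps^2\|\varphi\|^2 . &\qedhere
\end{align*}
\end{proof}

\section{Self-shrinkers with Gaussian area less than two}\label{Section2}

Throughout this section we assume $\Theta<2$. Every component of $\Sigma$ is a regular shrinker and thus has Gaussian area at least $1$. So $\Sigma$ is connected, and the kernel of $L$ consists of the constants. Let
\begin{align*}
 \kappa:=\inf\big(\operatorname{spec}(-L)\setminus\{0\}\big).
\end{align*}
The linear functions show that $\kappa\leq1$. If $\bar\psi:=\Theta^{-1}\int\psi\,d\gamma$ denotes the mean value of $\psi\in L^2(\gamma)$, then
\begin{align}\label{gap}
 (\psi,S_t\psi)\leq\|\bar\psi\|^2+e^{-\kappa t}\,\|\psi-\bar\psi\|^2 .
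\end{align}

On a plane one has the commutation relation $\nabla K_t\varphi=e^{-t}K_t\nabla\varphi$, see \cite{BGL}. The usual intrinsic substitute comes from the Bochner formula and needs a lower curvature bound, which we do not have. We differentiate the explicit kernel instead. The error is then the remainder of the monotonicity formula.

\begin{lemma}\label{lemcomm}
Let $\varphi$ be in the domain of $L$, and put $Q_\varphi(t):=\int|\nabla\varphi|^2q_t\,d\gamma$. Then $\int_0^\infty Q_\varphi\,dt=\eps\|\nabla\varphi\|^2$, and for all $t>0$
\begin{align}\label{comm}
 e^t\,(-L\varphi,K_t\varphi)\leq(\nabla\varphi,S_t\nabla\varphi)+\eps\|\nabla\varphi\|^2+\|\varphi\|\sqrt{\Theta\,Q_\varphi(t)} .
\end{align}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{mass}. The function $K_t\varphi$ is smooth on $\R^n$, and
\begin{align}\label{grad1}
 DK_t\varphi(x)=\rho\int\varphi(y)\,\frac{y-\rho x}{\tau}\,K_t(x,y)\,d\gamma(y).
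\end{align}
We check that $K_t\varphi\in W^{1,2}(\gamma)$. For a unit vector $v$, the inequalities $K_t1(x\pm v)\leq\Theta$ give
\begin{align*}
 \int\cosh\Big(\frac\rho\tau\langle v,y-\rho x\rangle\Big)K_t(x,y)\,d\gamma(y)\leq\Theta\,e^{\frac{\rho^2}{2\tau}} .
\end{align*}
So $\int|y-\rho x|^2K_t(x,y)\,d\gamma(y)$ is bounded independently of $x$. By \eqref{grad1} we get $|DK_t\varphi|^2\leq C(n,t)\,K_t(\varphi^2)$, which is integrable. The value of $C(n,t)$ plays no role.

If $\varphi\in C_c^\infty(\Sigma)$, we apply \eqref{firstvar} to $X=\varphi v$ for all constant vectors $v$. This turns \eqref{grad1} into
\begin{align}\label{grad2}
 DK_t\varphi(x)=\rho\int\big(\nabla\varphi(y)-\varphi(y)Z_t(x,y)\big)K_t(x,y)\,d\gamma(y).
\end{align}
For fixed $x$ both sides are continuous in $\varphi\in W^{1,2}(\gamma)$. By Lemma~\ref{lemcut}, \eqref{grad2} holds for our $\varphi$. Therefore
\begin{align*}
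 e^t(-L\varphi,K_t\varphi)&=e^t(\nabla\varphi,\nabla K_t\varphi)\\
 &=(\nabla\varphi,K_t\nabla\varphi)-\iint\varphi(y)\langle\nabla\varphi(x),Z_t(x,y)\rangle K_t\,d\gamma\,d\gamma .
\end{align*}
By Theorem~\ref{thmcomp}, the first term is at most $(\nabla\varphi,S_t\nabla\varphi)+\eps\|\nabla\varphi\|^2$. The square of the double integral is at most
\begin{align*}
 \iint\varphi(y)^2K_t\,d\gamma\,d\gamma\ \iint|\nabla\varphi(x)|^2|Z_t(x,y)|^2K_t\,d\gamma\,d\gamma\leq\Theta\|\varphi\|^2\,Q_\varphi(t). &\qedhere
\end{align*}
\end{proof}

We write $[g]_I$ for the mean value of a function $g(t)$ over a compact interval $I\subset(0,\infty)$.

\begin{lemma}\label{lemavg}
Let $\lambda>0$, and let $\varphi_j$ be functions in the domain of $L$ with $\|\varphi_j\|=1$ and $\|(L+\lambda)\varphi_j\|\to0$. Assume that $(\nabla\varphi_j,S_t\nabla\varphi_j)\leq b(t)\|\nabla\varphi_j\|^2$ for all $j$ and $t$, where $b$ is continuous. Then
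\begin{align}\label{avg}
 \big[e^{(1-\lambda)t}-b(t)\big]_I\leq\eps\,[1+e^t]_I+\sqrt{\frac{\Theta\eps}{\lambda|I|}}\qquad\text{for every }I .
\end{align}
\end{lemma}

\begin{proof}
We have $\|\nabla\varphi_j\|^2\to\lambda$, and $(\varphi_j,S_t\varphi_j)\to e^{-\lambda t}$ uniformly on $I$. By Theorem~\ref{thmcomp},
\begin{align*}
 (-L\varphi_j,K_t\varphi_j)=\lambda(\varphi_j,K_t\varphi_j)+o(1)\geq\lambda(e^{-\lambda t}-\eps)+o(1).
\end{align*}
We insert this into \eqref{comm} and divide by $\lambda$. This gives
\begin{align*}
 e^{(1-\lambda)t}-b(t)\leq\eps(1+e^t)+\lambda^{-1}\sqrt{\Theta\,Q_{\varphi_j}(t)}+o(1).
\end{align*}
Now we average over $I$ and use $\big[\sqrt{Q_{\varphi_j}}\,\big]_I^2\leq[Q_{\varphi_j}]_I\leq\eps\|\nabla\varphi_j\|^2/|I|$.
\end{proof}

\begin{proposition}\label{propgap}
We have $\kappa\geq\frac1{12}(2-\Theta)^2$.
\end{proposition}

\begin{proof}
Let $\lambda\in(0,1]$ be in the spectrum of $-L$. Lemma~\ref{lemavg} applies with $b=1$. For $I=[T,T+1]$ it yields
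\begin{align*}
 \big[e^t(e^{-\lambda t}-\eps)\big]_I\leq\Theta+\sqrt{\frac{\Theta\eps}{\lambda}}\leq\frac{4}{\sqrt\lambda}.
\end{align*}
On $I$ we have $e^t\geq e^T$ and $e^{-\lambda t}\geq1-\lambda(T+1)$. Hence
\begin{align*}
 1-\eps-\lambda(T+1)\leq4e^{-T}\lambda^{-\frac12}.
\end{align*}
We choose $T=\log(4\lambda^{-3/2})$, so that the right-hand side equals $\lambda$. As $\log\frac1\lambda\leq2(\lambda^{-1/2}-1)$, we obtain
\begin{align*}
 2-\Theta=1-\eps\leq\lambda(T+2)\leq(\log4-1)\lambda+3\sqrt\lambda\leq\sqrt{12\lambda}. &\qedhere
\end{align*}
\end{proof}

\begin{remark}
A spectral gap for $\Theta<2$ can also be approached through Brendle's logarithmic Sobolev inequality \cite{Brendle}. The advantage of \eqref{avg} is the free function $b$, which we use twice below.
\end{remark}

From now on let $\eps\leq\frac1{16}$ and $I=[\frac12,2]$. Then
\begin{align*}
 [e^t]_I=\tfrac23\big(e^2-e^{\frac12}\big)\in(3.826,\,3.827),\qquad [1-e^{-t}]_I=1-\tfrac23\big(e^{-\frac12}-e^{-2}\big)>0.685,
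\end{align*}
and $\sqrt{\Theta\eps/|I|}\leq\sqrt{17/384}<0.211$. So \eqref{avg} becomes
\begin{align}\label{num}
 \big[e^{(1-\lambda)t}-b(t)\big]_I\leq0.302+\frac{0.211}{\sqrt\lambda}.
\end{align}

\begin{lemma}\label{lemone}
If $\eps\leq\frac1{16}$, then $\kappa=1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{propgap} we have $\kappa>\frac1{16}$. In particular, $\kappa$ belongs to the spectrum of $-L$. Assume that $\kappa<1$. We choose unit vectors $\varphi_j$ in the spectral subspaces of intervals $[\kappa,\kappa_j)$ with $1>\kappa_j\downarrow\kappa$. They are orthogonal to every linear function $\ell=\langle\cdot,v\rangle$. Hence
\begin{align*}
 \int\langle\nabla\varphi_j,v\rangle\,d\gamma=(\nabla\varphi_j,\nabla\ell)=(\varphi_j,\ell)=0 .
\end{align*}
So $\nabla\varphi_j$ has mean value zero, and by \eqref{gap} we may take $b(t)=e^{-\kappa t}$. Then \eqref{num} reads
\begin{align*}
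 \big[e^{-\kappa t}(e^t-1)\big]_I\leq0.302+\frac{0.211}{\sqrt\kappa}.
\end{align*}
If $\frac13\leq\kappa<1$, the left-hand side is at least $[1-e^{-t}]_I>0.685$, while the right-hand side is less than $0.67$. If $\frac1{16}<\kappa<\frac13$, the left-hand side is at least $2.826\,e^{-2/3}>1.4$, while the right-hand side is less than $1.2$. Both cases are impossible.
\end{proof}

\begin{definition}
The \emph{mean tangent projection} of $\Sigma$ is the symmetric matrix
\begin{align*}
 A:=\frac1\Theta\int_\Sigma P_y\,d\gamma(y).
\end{align*}
\end{definition}

Its eigenvalues lie in $[0,1]$, and $\tr A=m$. For $\ell=\langle\cdot,v\rangle$ we have $\nabla\ell=P_yv$ and $L\ell=-\ell$. Thus
\begin{align}\label{cov}
 \|\ell\|^2=\|\nabla\ell\|^2=\Theta\,\langle Av,v\rangle .
\end{align}
The next statement says that $\Sigma$ cannot extend only a little into some direction. It takes the place of the excess decay in Allard's proof.

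\begin{proposition}\label{propquarter}
If $\eps\leq\frac1{16}$, then every non-zero eigenvalue of $A$ is at least $\frac14$.
\end{proposition}

\begin{proof}
Let $Av=av$ with $|v|=1$ and $a>0$, and let $\ell=\langle\cdot,v\rangle$. By \eqref{cov} we have $\|\ell\|^2=\|\nabla\ell\|^2=a\Theta>0$. The mean value of $\nabla\ell$ is the constant $av$, and $\|av\|^2=a\|\nabla\ell\|^2$. By \eqref{gap} and Lemma~\ref{lemone},
\begin{align*}
 (\nabla\ell,S_t\nabla\ell)\leq\big(a+(1-a)e^{-t}\big)\|\nabla\ell\|^2 .
\end{align*}
We apply \eqref{num} with $\varphi_j=\ell/\|\ell\|$, $\lambda=1$ and $b(t)=a+(1-a)e^{-t}$. The result is $(1-a)[1-e^{-t}]_I\leq0.513$. Hence $1-a\leq\frac{0.513}{0.685}<\frac34$.
\end{proof}

Now we bound the distance of $A$ from a projection. The argument is a symmetric two-point version of the estimate of the tilt by the height in \cite{Allard}.

\begin{proposition}\label{proptilt}
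If $\kappa=1$, then $\eps\geq(\log2-\frac12)\tr(A-A^2)$.
\end{proposition}

\begin{proof}
Note that $\tr(P_yP_x^\perp)=\frac12|P_x-P_y|^2$. We estimate
\begin{align*}
 E(t):=\frac12\iint|P_x-P_y|^2K_t(x,y)\,d\gamma(x)\,d\gamma(y)
\end{align*}
from both sides. Regard $P$ as a matrix valued function on $\Sigma$ with mean value $A$. By $K_t\geq p_t$, $S_t1=1$ and \eqref{gap},
\begin{align}\label{Elow}
 E(t)\geq\|P\|^2-(P,S_tP)\geq(1-\rho)\|P-A\|^2=(1-\rho)\,\Theta\tr(A-A^2).
\end{align}

For the upper bound we fix $x\in\Sigma$ and use \eqref{firstvar} with
\begin{align*}
 X(y)=P_x^\perp(y-\rho x)=\frac\tau\rho\,Z_t(y,x),\qquad \dv_\Sigma X=\tr(P_yP_x^\perp).
\end{align*}
Integration over $x$ gives
\begin{align*}
 E(t)=\frac{\tau}{\rho^2}\iint\Big(|Z_t(y,x)|^2+\rho\,\langle Z_t(y,x),Z_t(x,y)\rangle\Big)K_t\,d\gamma\,d\gamma .
\end{align*}
These integrals converge, since $|y|\in L^2(\gamma)$ and $K_t1\leq\Theta$. The symmetry of $K_t$ and the Cauchy--Schwarz inequality yield
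\begin{align}\label{Eup}
 E(t)\leq\frac{\tau(1+\rho)}{\rho^2}\int q_t\,d\gamma .
\end{align}
We combine \eqref{Elow} and \eqref{Eup} and integrate in $t$. By \eqref{mass},
\begin{align*}
 \Theta\eps=\int_0^\infty\!\!\int q_t\,d\gamma\,dt\geq\Theta\tr(A-A^2)\int_0^1\frac{\rho\,d\rho}{(1+\rho)^2}.
\end{align*}
The last integral equals $\log2-\frac12$.
\end{proof}

We can now prove the main theorem in the regular case.

\begin{theorem}\label{thmreg}
A regular shrinker with $\Theta\leq\frac{17}{16}$ is an $m$-dimensional linear subspace, with the origin removed if it is of the second type.
\end{theorem}

\begin{proof}
Let $m+k$ be the dimension of the linear span of $\Sigma$. By \eqref{cov} this is the rank of $A$. If $k=0$, then $\Sigma$ is open in its span, and it is closed in the span or in the punctured span. The claim follows in this case.

Assume that $k\geq1$. We write the non-zero eigenvalues of $A$ as $1-\beta_1,\dots,1-\beta_{m+k}$. By Proposition~\ref{propquarter} and $\tr A=m$,
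\begin{align*}
 0\leq\beta_i\leq\tfrac34,\qquad\sum_i\beta_i=k,\qquad\tr(A-A^2)=\sum_i\beta_i(1-\beta_i).
\end{align*}
If $k\geq2$, then $\tr(A-A^2)\geq\frac k4\geq\frac12$. If $k=1$, then $\tr(A-A^2)=1-\sum\beta_i^2$. Let $\beta$ be the largest $\beta_i$. For $\beta\leq\frac12$ we have $\sum\beta_i^2\leq\frac12$, and for $\frac12\leq\beta\leq\frac34$ we have $\sum\beta_i^2\leq\beta^2+(1-\beta)^2\leq\frac58$. In all cases $\tr(A-A^2)\geq\frac38$. Lemma~\ref{lemone} and Proposition~\ref{proptilt} now give
\begin{align*}
 \eps\geq\tfrac38\big(\log2-\tfrac12\big)>0.072>\tfrac1{16},
\end{align*}
a contradiction.
\end{proof}

\section{Varifolds with density at most $\frac{17}{16}$}\label{Section3}

It remains to remove the regularity assumption. We use the following classical facts.

\begin{theorem}[Allard \cite{Allard}, see also \cite{Simon}]\label{thmallard}
Let $V$ be an integral $m$-varifold in an open subset of $\R^n$ with generalized mean curvature in $L^p_{\rm loc}$, $p>m$, and let $x\in\spt V$.
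\begin{enumerate}
\item The density $\theta(x)\geq1$ exists. There are tangent cones at $x$, and each of them is a stationary integral cone with density $\theta(x)$ at the vertex.
\item If $V$ is a stationary cone and $x\neq0$, then each tangent cone at $x$ is the product of a line and a stationary integral cone of dimension $m-1$.
\item If $\theta(x)=1$, then near $x$ the varifold is an embedded $C^{1,\alpha}$ submanifold of multiplicity one.
\end{enumerate}
\end{theorem}

If $H=-y^\perp$, then the submanifold in the last statement is smooth by elliptic regularity. We first treat cones, by the usual dimension reduction.

\begin{lemma}\label{lemcone}
A stationary integral $m$-dimensional cone $C\neq0$ with density $\Theta\leq\frac{17}{16}$ at the vertex is a plane of multiplicity one.
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=1$ the cone consists of $2\Theta<3$ rays, counted with multiplicity. Their directions add up to zero, so $C$ is a line.

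Let $m\geq2$ and $x\in\spt C\setminus\{0\}$. By \eqref{liyau} we have $\theta(x)\leq\Theta$. The second part of Theorem~\ref{thmallard} and the induction hypothesis give $\theta(x)=1$. By the third part, $\spt C\setminus\{0\}$ is a regular shrinker of the second type, and $C$ has multiplicity one. Theorem~\ref{thmreg} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmshr} and Corollary~\ref{correg}]
Let $V$ be as in the first part of the corollary, and let $x\in\spt V$ with $\theta(x)\leq\frac{17}{16}$. Lemma~\ref{lemcone}, applied to a tangent cone at $x$, gives $\theta(x)=1$. So $x$ is a regular point by Theorem~\ref{thmallard}.

Now let $V$ be as in Theorem~\ref{thmshr}. Its mean curvature is locally bounded, and by \eqref{liyau} all its densities are at most $\frac{17}{16}$. By what we have just shown, $V$ is a regular shrinker of the first type with multiplicity one. Theorem~\ref{thmreg} says that it is a plane.

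Finally, consider a point that is reached by a mean curvature flow of closed submanifolds at its first singular time, and assume that its Gaussian density is at most $\frac{17}{16}$. There is a tangent flow at this point. Its slice at time $-\frac12$ is an integral varifold with $H=-y^\perp$ whose Gaussian area equals the Gaussian density, see \cite{Huisken,Ilmanen}. By Theorem~\ref{thmshr} this density is $1$. Points of Gaussian density $1$ are regular by White's theorem \cite{White}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmvol} and Proposition~\ref{propeig}]
Let $f:M\to\Sp^n$ be minimal with $\Vol(M)=\Theta\Vol(\Sp^m)$ and $\Theta<2$. The cone over $f$ is a stationary integral varifold of dimension $m+1$ with Gaussian area $\Theta$. Its density at a point of $\Sp^n$ is the number of preimages under $f$. By \eqref{liyau}, $f$ is an embedding, and the punctured cone is a regular shrinker. So Theorem~\ref{thmvol} follows from Theorem~\ref{thmreg}.

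Let $\psi$ be a first eigenfunction of the connected manifold $M$, and write $\lambda_1(M)=\alpha(\alpha+m-1)$ with $\alpha>0$. The function $u(rz)=r^\alpha\psi(z)$ is harmonic on the cone and lies in $W^{1,2}(\gamma)$. It satisfies $Lu=-\alpha u$, hence $\alpha\geq\kappa$. Thus $\lambda_1(M)\geq(m-1)\kappa$, and Proposition~\ref{propgap} gives the claim.
\end{proof}

We end with the conformal volume. The idea of bounding it by the density of a singular minimal filling is due to Bernstein and Ketover \cite{BK}, who used it for surfaces. We regard $\Sp^n$ as the boundary of the Poincar\'e ball $\mathbb H^{n+1}$ and need the following result.

\begin{theorem}[Anderson \cite{Anderson}, Lin \cite{Lin}]\label{thmfill}
Let $\Gamma\subset\Sp^n$ be a smooth closed embedded submanifold of dimension $m<n$. There is a locally area-minimizing flat $(m+1)$-chain $T$ modulo two in $\mathbb H^{n+1}$, without boundary, such that $\spt T\cup\Gamma$ is compact and is, near $\Gamma$, a $C^1$ submanifold with boundary $\Gamma$ that meets $\Sp^n$ orthogonally.
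\end{theorem}

\begin{proof}[Proof of Proposition~\ref{propconf}]
Assume that $V_c(f)\leq\frac{17}{16}\Vol(\Sp^m)$. A double point would give $V_c(f)\geq2\Vol(\Sp^m)$ by \cite{LiYau}. So $f$ is an embedding, and $m<n$ because $M$ is not a sphere. Let $T$ be the chain of Theorem~\ref{thmfill} for $\Gamma=f(M)$. Its varifold is integral and stationary in $\mathbb H^{n+1}$.

Let $x\in\spt T$, and move $x$ to the center of the ball by a M\"obius transformation $\Phi$. Consider the mass of $T$ in the geodesic ball of radius $r$ about $x$, divided by the volume of a ball of radius $r$ in $\mathbb H^{m+1}$. This ratio is non-decreasing in $r$ by \cite{Anderson}. It tends to $\theta(x)$ as $r\to0$. By the boundary behavior of $T$, it tends to $\Vol(\Phi(\Gamma))/\Vol(\Sp^m)$ as $r\to\infty$. Hence $\theta(x)\leq\frac{17}{16}$.

The Euclidean metric of the ball is conformal to the hyperbolic one. With respect to it, the varifold has the same densities and locally bounded mean curvature. By Corollary~\ref{correg} it has no singular points. So $\spt T\cup\Gamma$ is a compact $C^1$ manifold with boundary $\Gamma$, and $M$ is a boundary. This is a contradiction.
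\end{proof}

\end{document}
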